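\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Conical structure under weak curvature assumptions]{Conical structure for shrinking Ricci solitons under weak curvature assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A shrinking Ricci soliton of any dimension with $|\Ric|\leq 1/100$ near infinity is shown to be smoothly asymptotic to a cone. If only the scalar curvature converges to zero, then the soliton is asymptotic to a metric cone in the Gromov--Hausdorff sense, and smoothly so away from a set of codimension four. The last conclusion holds under the sharp condition that the upper limit of the scalar curvature is less than one.
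\end{abstract}

\maketitle

\section{Introduction}

This paper studies how much must be assumed about the curvature of a shrinking Ricci soliton for it to be asymptotic to a cone. By a gradient shrinking Ricci soliton we mean a complete connected manifold $(M^n,g)$ with a function $f$ satisfying
\begin{equation}
\Ric+\Hess(f)=\frac12\,g. \label{soliton}
\end{equation}
These manifolds generate self-similar Ricci flows and model type-I singularities \cite{EMT}. They are classified for $n\leq 3$ \cite{H,P,N,NW,CCZ}. In particular, in dimension three the scalar curvature $S$ equals $1$ or $\frac32$ identically, unless $M$ is the Gaussian soliton $\mathbb R^3$. In higher dimensions no classification is known, but Kotschwar and Wang \cite{KW} proved that an asymptotically conical soliton is determined by its cone.

Let us call an open set $U\subset M$ \emph{conical} if there are a Riemannian manifold $(\Sigma,g_\Sigma)$, possibly incomplete, and a diffeomorphism $\Phi:(0,\infty)\times\Sigma\to U$ such that the maps $\Phi_R(r,z)=\Phi(Rr,z)$ satisfy
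\[
R^{-2}\,\Phi_R^*g\to g_c=dr^2+r^2g_\Sigma\quad\text{in }C^\infty_{loc}\text{ as }R\to\infty.
\]
If $\Sigma$ is closed and $M\setminus U$ is compact, then $M$ is $C^k$ asymptotic to a cone for all $k$, in the sense of \cite{KW}.

Munteanu and Wang proved that $M$ is $C^k$ asymptotic to a cone if $n=4$ and $S\to0$ at infinity \cite{MW1}, and in every dimension if $\Ric\to0$ at infinity \cite{MW2}. They remarked that a bound $|\Ric|\leq\delta(n)$ near infinity suffices; their argument requires $\delta(n)\leq(8n)^{-5}$. The condition $S\to0$ is also enough when the curvature is bounded, see \cite[Theorem 5.1]{WW}, and \cite{WW} contains further criteria in terms of curvature integrals. In dimension five, the curvature is bounded if $S$ is bounded and the entropy exceeds $-\log2$ \cite{LOQW}. For K\"ahler solitons there are complex analytic criteria \cite{CD,LZ}.

Our first result removes the dependence on the dimension. Norms of tensors are full Hilbert--Schmidt norms, so that $|\Ric|^2=R_{ij}R_{ij}$.

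\begin{theorem}\label{A}
Let $(M,g,f)$ be a noncompact gradient shrinking Ricci soliton with $|\Ric|\leq\frac1{100}$ outside a compact set. Then $M$ is $C^k$ asymptotic to a cone for all $k$. If $|\Ric|\leq\frac1{100}$ everywhere, then $M$ is the Gaussian soliton.
\end{theorem}

Since $|\Ric|=1/\sqrt2$ on $\mathbb S^2\times\mathbb R^{n-2}$, the bound is optimal up to a factor less than $71$ in all dimensions $n\geq3$. The second assertion improves the gap theorem of Munteanu and M.-T. Wang \cite{MWa}, whose threshold tends to zero as $n$ grows. A local version of that theorem is given in \cite{ChZ}.

One would like to assume only that $S\to0$, as in dimension four. The next two results concern the scalar curvature alone. We denote by $p$ a minimum point of $f$.

\begin{theorem}\label{B}
Let $(M,g,f)$ be a noncompact gradient shrinking Ricci soliton of dimension $n\geq4$ with $\limsup_{x\to\infty}S(x)<1$. Then there is a closed union $Z$ of integral curves of $\nabla f$ such that $M\setminus Z$ is conical, and for each $\eps>0$ there is a constant $C$ with
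\begin{equation}
\Vol\left\{x\in B(p,R):\ d(x,Z)<\lambda\ \text{ or }\ |\Rm|(x)>\lambda^{-2}\right\}\leq C\,\lambda^{4-\eps}R^{n-4+\eps} \label{codim}
\end{equation}
for all $1\leq\lambda\leq R$. Moreover, $Z$ has measure zero outside a compact set, and $M$ has Euclidean volume growth.
\end{theorem}

\begin{theorem}\label{C}
Let $(M,g,f)$ be a noncompact gradient shrinking Ricci soliton of dimension $n\geq 4$ with $S\to0$ at infinity. Then, as $R\to\infty$, the spaces $(M,R^{-2}g,p)$ converge in the pointed Gromov--Hausdorff sense to the metric cone over a compact metric space. The smooth cone of Theorem \ref{B} is open and dense in the limit.
\end{theorem}

Both the threshold $1$ and the codimension $4$ in Theorem \ref{B} are sharp. The cylinder $\mathbb S^2\times\mathbb R^{n-2}$ has $S=1$ and volume growth of order $R^{n-2}$. The soliton $N^4$ of Feldman, Ilmanen and Knopf \cite{FIK} on the blow-up of $\mathbb C^2$ has $S=(2-\sqrt2)/\varphi$, where $\varphi\geq1$ is the normalized moment map. So $N\times\mathbb R^{n-4}$ satisfies the hypothesis, while the left side of (\ref{codim}) is at least of order $R^{n-4}$ for large fixed $\lambda$.

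We do not know whether $S\to0$ forces $Z$ to be compact when $n\geq5$; this is what separates Theorem \ref{C} from smooth convergence on the whole end. The preprint \cite{O} constructs singular Ricci flows of high dimension with bounded scalar curvature, which suggests that no local argument can settle this question.

The works closest to Theorems \ref{B} and \ref{C} are the following. Li and Wang \cite[Theorem 1.7]{LW2} proved a curvature estimate for arbitrary shrinking solitons, with growth $R^{n-2+\eps}$. For bounded $S$, Li and Zhang \cite{LZ}, building on \cite{FL}, showed that the regular part of the final time slice is a smooth cone. They reduced Gromov--Hausdorff convergence to local compactness of that slice, and verified this for $n=4$ and for a class of K\"ahler solitons. They also obtained codimension four in the K\"ahler case by ruling out the tangent flow $\mathbb S^2\times\mathbb R^{n-2}$.

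Theorem \ref{A} is proved by the maximum principle, in place of the $L^p$ estimates of \cite{MWa,MW2}, where $p$ must grow with $n$. The idea of controlling the change of $\Rm$ through derivative estimates for $\Ric$ comes from \cite{W,CW}. Theorem \ref{B} relies on quantitative stratification \cite{CN,G}, in the form developed by Bamler \cite{B1,B2} and carried over to shrinking solitons in \cite{LW2}. We apply it to $M\times\mathbb S^2$, which has no almost static points at large scales. Theorem \ref{C} then follows from a Sobolev inequality on the region of small curvature.

\section{Curvature estimates}

We prove Theorem \ref{A} in this section. Normalize $f$ so that $S+|\nabla f|^2=f$. Then $|\nabla f|^2\leq f$, because $S\geq0$ by \cite{C}. By \cite{CZ},
\begin{equation}
\big|2\sqrt f-d(p,\cdot)\big|\leq C, \label{f}
\end{equation}
so the sets $D(r)=\{f\leq r\}$ are compact. Throughout, $c$ denotes constants depending only on $n$, and $C$ constants that may depend on the soliton.

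With $\Delta_f=\Delta-\langle\nabla f,\nabla\rangle$, we have the standard identities $\Delta_ff=\frac n2-f$ and
\begin{align}
\nabla_lR_{ijkl}&=R_{ijkl}f_l=\nabla_jR_{ik}-\nabla_iR_{jk}, \label{id}\\
\Delta_fR_{ij}&=R_{ij}-2R_{ikjl}R_{kl}, \label{idRic}\\
\Delta_fR_{ijkl}&=R_{ijkl}-R_{ijpq}R_{klpq}-2R_{ipkq}R_{jplq}+2R_{iplq}R_{jpkq}. \label{idRm}
\end{align}
For a tensor $T$ with $m$ indices, commuting derivatives gives
\begin{equation}
\Delta_f\nabla_aT=\nabla_a\Delta_fT+\frac12\nabla_aT+2\sum_{s=1}^mR_{bai_sq}\nabla_bT_{i_1\dots q\dots i_m}. \label{comm}
\end{equation}
Here the terms containing $\Ric$ and $\Hess(f)$ have been combined by (\ref{soliton}), and those containing $\nabla_bR_{bai_sq}-f_bR_{bai_sq}$ vanish by (\ref{id}). Put
\[
E_k=\Big(\Delta_f-1-\frac k2\Big)\nabla^k\Rm,\qquad F_k=\Big(\Delta_f-1-\frac k2\Big)\nabla^k\Ric.
\]

\begin{lemma}\label{alg}
On any gradient shrinking Ricci soliton,
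\begin{align*}
|E_0|&\leq(1+2\sqrt2)|\Rm|^2,\qquad |E_1|\leq(2+8\sqrt2)|\Rm||\nabla\Rm|,\\
|F_0|&\leq\sqrt2\,|\Rm||\Ric|,\qquad |F_1|\leq\sqrt2\,|\nabla\Rm||\Ric|+3\sqrt2\,|\Rm||\nabla\Ric|,\\
|F_2|&\leq\sqrt2\,|\nabla^2\Rm||\Ric|+4\sqrt2\,|\nabla\Rm||\nabla\Ric|+6\sqrt2\,|\Rm||\nabla^2\Ric|.
\end{align*}
Furthermore,
\begin{equation}
\frac12\langle\nabla f,\nabla|\Rm|^2\rangle\leq-|\Rm|^2+2\sqrt3\,|\nabla^2\Ric||\Rm|+2|\Ric||\Rm|^2. \label{drift}
\end{equation}
\end{lemma}

\begin{proof}
Let $W$ be an algebraic curvature tensor. The map $A_{ik}\mapsto W_{ijkl}A_{jl}$ is self-adjoint on the space of all two-tensors, and
\[
|W_{ijkl}A_{ik}A_{jl}|=\frac12\,|W_{ijkl}(A_{ik}A_{jl}-A_{il}A_{jk})|\leq\frac1{\sqrt2}|W||A|^2,
\]
since the tensor in parentheses has squared norm $2|A|^4-2|AA^T|^2$. Hence, if one index from each antisymmetric pair of $\nabla^j\Rm$ is contracted with a tensor $T$, the result has norm at most $|\nabla^j\Rm||T|/\sqrt2$. Every product in (\ref{idRic})--(\ref{comm}) is of this kind, apart from $R_{ijpq}R_{klpq}$, for which we use the Cauchy--Schwarz inequality.

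This gives the bounds for $E_0$ and $F_0$. By (\ref{comm}), $E_1$ is $\nabla E_0$ plus $8$ such products, $F_1$ is $\nabla F_0$ plus $4$, and $F_2$ is $\nabla F_1$ plus $6$, counted with multiplicity. The other three bounds follow from the Leibniz rule.

As in \cite{MWa,MW2}, the second Bianchi identity shows that the left side of (\ref{drift}) equals $2R_{ijkl}f_h\nabla_lR_{ijkh}$. By (\ref{id}) and (\ref{soliton}), this is
\[
4R_{ijkl}\nabla_l\nabla_jR_{ik}-|\Rm|^2+2R_{ijkl}R_{ijkh}R_{hl}.
\]
In the first term we may replace $R_{ijkl}$ by $\frac12(R_{ijkl}+R_{kjil})$, which has norm $\frac{\sqrt3}2|\Rm|$ by the first Bianchi identity. This proves (\ref{drift}).
\end{proof}

From now on $\delta=\frac1{100}$.

\begin{proposition}\label{max}
Let $\Omega\subset M$ be open with compact closure, and suppose $|\Ric|\leq\delta$ on $\overline\Omega$. Let $\phi$ be smooth on $\overline\Omega$, positive on $\Omega$, and satisfy
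\begin{equation}
\Delta_f\phi\geq-\phi,\qquad|\nabla\phi|^2\leq10^{-5}\phi,\qquad\langle\nabla f,\nabla\phi\rangle\leq\frac15\phi,\qquad\phi|\Rm|\leq1. \label{phi}
\end{equation}
Suppose also that
\begin{equation}
\phi^{3/2}|\nabla\Rm|\leq1,\qquad\phi^{1/2}|\nabla\Ric|\leq\delta,\qquad\phi|\nabla^2\Ric|\leq\delta\qquad\text{on }\partial\Omega. \label{bdry}
\end{equation}
Then $\phi|\Rm|<1$ on $\Omega$.
\end{proposition}

\begin{proof}
Define
\[
u_k=\phi^{1+\frac k2}|\nabla^k\Rm|,\qquad v_k=\delta^{-1}\phi^{\frac k2}|\nabla^k\Ric|,
\]
so that $u_0,v_0\leq1$. Let $z=\phi^{\beta/2}|T|$ be one of $u_0,u_1,v_0,v_1,v_2$, where $T$ is $\nabla^k\Rm$ or $\delta^{-1}\nabla^k\Ric$, and let $E$ be $E_k$ or $\delta^{-1}F_k$ accordingly. Write $z'=\phi^{(\beta+1)/2}|\nabla T|$. Note that $\beta\in\{0,1,2,3\}$ and $\beta\leq k+2$.

By (\ref{phi}) we have $\Delta_f\phi^\beta\geq-\beta\phi^\beta$. The resulting negative term is absorbed by the term $(1+\frac k2)|T|^2$ in $\langle T,\Delta_fT\rangle$. Therefore
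\begin{align*}
\frac12\phi\,\Delta_fz^2&\geq z'^2-2\beta\,10^{-5/2}zz'-z\,\phi^{1+\beta/2}|E|\\
&\geq0.99\,z'^2-0.009\,z^2-z\,\phi^{1+\beta/2}|E|.
\end{align*}
Set $L=\frac{50}{99}\phi\,\Delta_f$. Using Lemma \ref{alg} and rounding up the coefficients, we obtain
\begin{align*}
Lu_0^2&\geq u_1^2-4, & Lu_1^2&\geq u_2^2-14u_1^2,\\
Lv_0^2&\geq v_1^2-\tfrac32, & Lv_1^2&\geq v_2^2-\tfrac92v_1^2-\tfrac32u_1v_1,
\end{align*}
and
\[
Lv_2^2\geq-9v_2^2-6u_1v_1v_2-\tfrac32u_2v_2.
\]
We apply the maximum principle three times. In each case (\ref{bdry}) shows that the asserted bound holds on $\partial\Omega$, so only interior maxima need to be considered.

The function $G_1=u_1^2+22u_0^2$ satisfies
\[
LG_1\geq u_2^2+8u_1^2-88.
\]
At an interior maximum $u_1^2\leq11$. Hence $G_1\leq33$, and in particular $u_1\leq6$.

Next, $\frac32u_1v_1\leq9v_1\leq\frac32v_1^2+\frac{27}2$. So $G_2=v_1^2+11v_0^2$ satisfies
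\[
LG_2\geq v_2^2+5v_1^2-30,
\]
and it follows in the same way that $G_2\leq17$.

Finally, $6u_1v_1v_2\leq81v_1^2+4v_2^2$ and $\frac32u_2v_2\leq u_2^2+v_2^2$. So $G_3=v_2^2+20G_2+G_1$ satisfies
\[
LG_3\geq6v_2^2-688.
\]
At an interior maximum $v_2^2\leq115$. We conclude that
\begin{equation}
v_2^2\leq G_3\leq115+340+33=488\quad\text{on }\Omega. \label{v2}
\end{equation}

Suppose now that $\phi|\Rm|=1$ at a point of $\Omega$. There $|\nabla^2\Ric|\leq\sqrt{488}\,\delta|\Rm|$ by (\ref{v2}). Since $2\sqrt{3\cdot488}+2<79$, inequality (\ref{drift}) gives
\[
\langle\nabla f,\nabla\log|\Rm|\rangle\leq-1+79\,\delta=-0.21.
\]
But this point is a maximum of $\phi|\Rm|$, so the left side equals $-\langle\nabla f,\nabla\log\phi\rangle\geq-0.2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Choose $r_0\geq n$ such that $|\Ric|\leq\delta$ wherever $f\geq r_0$. For $R>r_0$ let $\Omega=\{r_0<f<R\}$ and
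\[
w=f^a\Big(1-\frac fR\Big)^2,\qquad a=\frac15.
\]
Regarding $w$ as a function of $f$, we compute
\[
\frac{w'}w=\frac af-\frac2{R-f},\qquad\frac{w''}w=2\Big(\frac1{R-f}-\frac af\Big)^2-\frac{a+a^2}{f^2}.
\]
As $|\nabla f|^2\leq f$ and $f\geq n$, it follows that $\langle\nabla f,\nabla w\rangle\leq aw$, that
\[
\Delta_fw=w'\Big(\frac n2-f\Big)+w''|\nabla f|^2\geq-(2a+a^2)w\geq-w,
\]
and that
\[
\frac{|\nabla w|^2}w\leq\max\Big\{a^2f^{a-1},\frac{4f^{a+1}}{R^2}\Big\}\leq4.
\]

Let $m=\max_{\overline\Omega}w|\Rm|$. There is a constant $m_0\geq4\cdot10^5$, depending only on the geometry along $\{f=r_0\}$, with the following property. If $m\geq m_0$, then $\phi=w/m$ satisfies (\ref{phi}) and (\ref{bdry}), and $\phi|\Rm|<1$ on $\partial\Omega$. In that case $\phi|\Rm|$ takes the value $1$ in $\Omega$, contrary to Proposition \ref{max}. Thus $m<m_0$ for every $R$. Letting $R\to\infty$ yields
\[
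|\Rm|\leq m_0\,f^{-1/5}\quad\text{on }M\setminus D(r_0).
\]
So the curvature converges to zero at infinity. By \cite{MW2}, it then decays quadratically and $M$ is $C^k$ asymptotic to a cone for all $k$.

Suppose that $|\Ric|\leq\delta$ everywhere and $M$ is not flat. By what was just proved, $\Rm$ and its derivatives tend to zero at infinity. So Proposition \ref{max} applies to the constant $\phi=1/\max_M|\Rm|$ on $\Omega=\{f<R\}$ for all large $R$, and gives a contradiction. Hence $M$ is flat, $\Hess(f)=\frac12g$, and $M$ is the Gaussian soliton.
\end{proof}

\section{Volume estimates}

This section contains the proof of Theorem \ref{B}. We assume that $n\geq4$ and
\begin{equation}
S\leq\theta<1\quad\text{on }M\setminus D(r_0). \label{theta}
\end{equation}
Theorems \ref{B} and \ref{C} are clear for the Gaussian soliton, with $Z=\{p\}$. We exclude this case, so that $S>0$ by the strong maximum principle.

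Let $\psi_s$ be the flow of $\nabla f$. The metrics $g(t)=(1-t)\psi^*_{-\log(1-t)}g$, $t<1$, form a Ricci flow with $g(0)=g$, and
\begin{equation}
\psi_s^*g(t)=e^sg(t'),\qquad1-t'=e^{-s}(1-t). \label{scale}
\end{equation}
Let $U$ be the set of points having a neighborhood on which the curvature of $g(t)$ is bounded for $0\leq t<1$, and let $Z=M\setminus U$. Then $Z$ is closed, and it is invariant under $\psi_s$ by (\ref{scale}). The following lemma is essentially known, compare \cite{KW,LZ}.

\begin{lemma}\label{cone}
The set $U$ is conical, with $g_c=\lim_{t\to1}g(t)$. The radial function $r$ satisfies $r\circ\psi_s=e^{s/2}r$, $r^2\leq4f$ and $|r-d(p,\cdot)|\leq C$.
\end{lemma}

\begin{proof}
By the local estimates of Shi \cite{S}, $g(t)$ converges locally smoothly on $U$ to a metric $g_c$. Put $F=(1-t)f\circ\psi_{-\log(1-t)}$. Its gradient with respect to $g(t)$ is the fixed vector field $X=\nabla f$, and, with all quantities taken at time $t$,
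\begin{equation}
\partial_tF=-(1-t)S,\qquad\Hess(F)=\frac12g(t)-(1-t)\Ric,\qquad|X|^2=F-(1-t)^2S. \label{F}
\end{equation}
So $F$ converges locally smoothly on $U$ to a function $F_1$ with $f-\sup_M S\leq F_1\leq f$. With respect to $g_c$, we have $X=\nabla F_1$, $\Hess(F_1)=\frac12g_c$ and $|X|^2=F_1$.

If $F_1(x)=0$, then $x$ is fixed by $\psi_s$. Its scalar curvature at time $t$ is then $S(x)/(1-t)$, which is unbounded. Thus $F_1>0$ on $U$. The function $r=2\sqrt{F_1}$ has unit gradient and $r\circ\psi_s=e^{s/2}r$, while $\psi_s^*g_c=e^sg_c$. Hence $\Phi(r,z)=\psi_{2\log r}(z)$ identifies $(U,g_c)$ with the cone over $\Sigma=\{r=1\}$. Since $R^{-2}\psi_{2\log R}^*g=g(1-R^{-2})$, the set $U$ is conical. The last inequality follows from (\ref{f}).
\end{proof}

For $x\in U$, let $\rho(x)$ be the supremum of all $\sigma>0$ such that the $g_c$-ball of radius $\sigma$ about $x$ is relatively compact in $U$ and $|\Rm|\leq\sigma^{-2}$ on this ball for $1-\sigma^2\leq t<1$. Set $\rho=0$ on $Z$. On $U$, the function $\rho$ is $1$-Lipschitz for $g_c$ and is at most $r$. By (\ref{scale}),
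\begin{equation}
\rho\circ\psi_s=e^{s/2}\rho. \label{rhoscale}
\end{equation}
Integrating the Ricci flow equation over $[0,1)$ shows that $c^{-1}g\leq g_c\leq cg$ on $\{\rho\geq1\}$, and that for some $c_0=c_0(n)\geq 1$,
\begin{equation}
\rho(x)\geq1\quad\Longrightarrow\quad|\Rm|(x)\leq\rho(x)^{-2}\ \text{ and }\ \rho\geq\tfrac12\rho(x)\text{ on }B\big(x,\rho(x)/c_0\big). \label{rho}
\end{equation}
Together with (\ref{rhoscale}), this shows that $\rho$ is continuous on $M$.

We now recall what is needed from \cite{B1,B2}. For $x\in M$, let $\nu_t$ be the conjugate heat kernel measure based at $(x,0)$ and $\mathcal N_x(\tau)$ the pointed Nash entropy. The latter is nonincreasing in $\tau$ and bounded below by the entropy of the soliton. Write $\Box=\partial_t-\Delta$.

We call $x$ \emph{$(k,\eps,\sigma)$-symmetric} if $\mathcal N_x(\eps\sigma^2)-\mathcal N_x(\sigma^2/\eps)\leq\eps$ and there are smooth functions $h_1,\dots,h_k$ on $M\times[-\sigma^2/\eps,-\eps\sigma^2]$ such that, for all $i,j$,
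\begin{equation}
\int_{-\sigma^2/\eps}^{-\eps\sigma^2}\!\int_M\Big(\frac{|\Box h_i|}\sigma+\frac{|\langle\nabla h_i,\nabla h_j\rangle-\delta_{ij}|}{\sigma^2}+|\nabla^2h_i|^2\Big)\,d\nu_t\,dt\leq\eps. \label{sym}
\end{equation}
We call $x$ \emph{$(\eps,\sigma)$-static} if $\sigma^2\int_{-2\sigma^2}^{-\sigma^2}\int_M|\Ric|^2d\nu_t\,dt\leq\eps$. The $P^*$-ball of radius $\sigma$ about $(x,t)$ consists of the points $(x',t')$ with $|t'-t|\leq\sigma^2$ whose conjugate heat kernel measure at time $t-\sigma^2$ has $W_1$-distance less than $\sigma$ from that of $(x,t)$.

The facts below were proved by Bamler for closed flows. They hold for the flow of any shrinking soliton, without curvature assumptions, by the extension of his theory in \cite[Sections 5 and 6]{LW2}.

\begin{itemize}
\item[(a)] There is $\eps_0=\eps_0(n)>0$ such that $\mathcal N_x(\sigma^2)\geq-\eps_0$ implies $|\Rm|\leq(\eps_0\sigma)^{-2}$ on $B(x,\eps_0\sigma)$ at all times $t<1$ with $|t|\leq(\eps_0\sigma)^2$. See \cite[Theorem 1.5]{LW2}.

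\item[(b)] The time-zero slice of a $P^*$-ball of radius $\sigma$ has volume at most $c\,\sigma^n$. The $P^*$-ball of radius $\sigma$ about $(x,0)$ contains $B(x,\sigma)\times\{0\}$. See \cite[Section 9]{B1}.

\item[(c)] Let $k\geq0$, $\eps\in(0,1)$ and $0<\lambda\leq R$. Consider the points $x\in B(x_0,R)$ that are neither $(k+1,\eps,\sigma)$-symmetric nor $(\eps,\sigma)$-static for any $\sigma\geq\lambda$. The corresponding points $(x,0)$ are covered by at most $C(R/\lambda)^{k+\eps}$ $P^*$-balls of radius $\lambda$, where $C$ depends only on $\eps$, the dimension and the entropy. This is the quantitative stratification of \cite[Section 11]{B2}. It is stated there for almost selfsimilar and weakly split points. These are symmetric in our sense, after a change of $\eps$, by \cite[Sections 7 and 12]{B2}.

\item[(d)] Let $x_i$ be $(k,\eps_i,\sigma_i)$-symmetric with $\eps_i\to0$. A subsequence of the flows rescaled by $\sigma_i^{-2}$ converges to a metric soliton, whose slice at time $-1$ is a complete space $Y=Y'\times\mathbb R^k$. The singular set of $Y$ is invariant under $\mathbb R^k$ and has dimension at most $n-4$. The regular part satisfies (\ref{soliton}), and its compact subsets are smooth limits of subsets of $(M,\sigma_i^{-2}g(-\sigma_i^2))$. If $Y$ is the Gaussian soliton, then $\mathcal N_{x_i}(\sigma_i^2)\to0$. See \cite[Sections 2 and 15]{B2}.
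\end{itemize}

The following lemma uses the assumption $\theta<1$.

\begin{lemma}\label{reg}
There is $\eps_1>0$ such that $\mathcal N_x(\sigma^2)\geq-\eps_0$ whenever $\sigma\geq1$ and $x$ is $(n-3,\eps_1,\sigma)$-symmetric.
\end{lemma}

\begin{proof}
Otherwise, (d) produces a limit $Y=Y'\times\mathbb R^{n-3}$ that is not Gaussian. A nonempty singular set would have dimension at least $n-3$, so $Y$ is smooth. Thus $Y'$ is a complete nonflat three dimensional shrinking soliton, and its scalar curvature is at least $1$. As $n\geq4$, the volume of $Y$ is infinite.

However, $(M,\sigma_i^{-2}g(-\sigma_i^2))$ is isometric to $(M,(1+\sigma_i^{-2})g)$. By (\ref{theta}), its scalar curvature is at most $\theta$ outside a set of volume at most $2^{n/2}\Vol(D(r_0))$. This contradicts the smooth convergence.
\end{proof}

Static points prevent a direct use of (c). To remove them, consider the shrinking soliton $\widehat M=M\times\mathbb S^2$, where the sphere has curvature $\frac12$.

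\begin{lemma}\label{prod}
There is $\eps_2>0$ such that the following holds for all $\sigma\geq1$ and $(x,q)\in\widehat M$. The point $(x,q)$ is not $(\eps_2,\sigma)$-static. If it is $(n-3,\eps_2,\sigma)$-symmetric, then $x$ is $(n-3,\eps_1,\sigma)$-symmetric in $M$.
\end{lemma}

\begin{proof}
On $\widehat M$ we have $|\Ric|^2\geq\frac12(1-t)^{-2}$, and $1-t\leq3\sigma^2$ for $t\geq-2\sigma^2$. So the first assertion holds when $\eps_2<\frac1{18}$.

The heat kernel of $\widehat M$ is the product of those of the factors. Hence its Nash entropy is the sum of two nonincreasing functions, and the entropy condition passes to $M$ when $\eps_2\leq\eps_1$.

Rescale the flow by $\sigma^{-2}$, and let $I=[-1/\eps_1,-\eps_1]$. At time $t\in I$ the sphere has curvature
\[
K=\frac1{2(\sigma^{-2}-t)}\geq\frac1{2(1+1/\eps_1)}.
\]
Its conjugate heat kernel is the heat kernel of the unit sphere at time $\frac12\log(1+\sigma^2|t|)\geq\frac12\log(1+\eps_1)$. It is therefore bounded below by a positive multiple, depending only on $\eps_1$, of the normalized area measure $\omega$. So the integral of the integrand in (\ref{sym}) over $M\times\mathbb S^2\times I$, with respect to $d\nu_t\,d\omega\,dt$, is at most $C(\eps_1)\eps_2$.

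Let primes denote derivatives along $\mathbb S^2$. We have $(\Delta'h_i)^2\leq2|\nabla'^2h_i|^2$, and the Bochner formula gives
\[
K\int_{\mathbb S^2}|\nabla'h_i|^2d\omega=\int_{\mathbb S^2}\big((\Delta'h_i)^2-|\nabla'^2h_i|^2\big)d\omega\leq\int_{\mathbb S^2}|\nabla^2h_i|^2d\omega.
\]
Hence the integral of $|\Delta'h_i|+|\nabla'h_i|^2$ is at most $C(\eps_1)\sqrt{\eps_2}$. The operator $\Box$ and the inner product of gradients on $M$ differ from those on $\widehat M$ by $\Delta'h_i$ and $\langle\nabla'h_i,\nabla'h_j\rangle$, and the Hessian on $M$ is a block of that on $\widehat M$. By Fubini's theorem, if $\eps_2$ is small, there is $q'\in\mathbb S^2$ for which the functions $h_i(\cdot,q',\cdot)$ satisfy (\ref{sym}) on $M$ with $\eps_1$.
\end{proof}

\begin{proposition}\label{vol}
For each $\eps>0$ there is $C$ such that, for all $x_0\in M$ and $1\leq\lambda\leq R$,
\[
\Vol\big(\{\rho<\lambda\}\cap B(x_0,R)\big)\leq C\,\lambda^{4-\eps}R^{n-4+\eps}.
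\]
\end{proposition}

\begin{proof}
We may assume $\eps\leq\eps_2$. Suppose $\eps_0\sigma\geq1$ and $\mathcal N_x(\sigma^2)\geq-\eps_0$. By (a), the ball $B(x,\eps_0\sigma)$ lies in $U$, the metrics $g$ and $g_c$ are comparable on it, and $\rho(x)\geq\sigma/c$. Consequently there is $c_1=c_1(n)\geq 1$ such that $\rho(x)<\lambda$ implies $\mathcal N_x(\sigma^2)<-\eps_0$ for all $\sigma\geq c_1\lambda$. If $c_1\lambda>R$, the proposition follows from (b), so we assume $c_1\lambda\leq R$.

Fix $q\in\mathbb S^2$. By Lemmas \ref{reg} and \ref{prod}, if $\rho(x)<\lambda$, then $(x,q)$ is neither $(n-3,\eps,\sigma)$-symmetric nor $(\eps,\sigma)$-static for any $\sigma\geq c_1\lambda$. Apply (c) to $\widehat M$ with $k=n-4$. It covers all such points with $x\in B(x_0,R)$ by at most $C(R/\lambda)^{n-4+\eps}$ $P^*$-balls of radius $c_1\lambda$.

The projection to $M$ is $1$-Lipschitz and preserves conjugate heat kernel measures. So it maps each of these balls into a $P^*$-ball of the same radius in $M$. By (b), each contributes volume at most $c\,\lambda^n$.
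\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Lemma \ref{cone} shows that $M\setminus Z$ is conical. By (\ref{rho}), the set in (\ref{codim}) lies in $\{\rho<c_0\lambda\}$, except possibly where $\rho=\lambda$ when $c_0=1$; in any case it lies in $\{\rho<2c_0\lambda\}$. So (\ref{codim}) follows from Proposition \ref{vol} on the ball $B(p,2c_0R)$.

Let $K\subset M\setminus D(r_0)$ be compact. For $s\geq0$ we have $f\leq f\circ\psi_s\leq e^sf$, so $\psi_s(K)\subset B(p,Ce^{s/2})\setminus D(r_0)$. There $\Delta f=\frac n2-S\geq\frac n2-\theta$. Since $Z$ is invariant, Proposition \ref{vol} with $\eps=1$ gives
\[
e^{(\frac n2-\theta)s}\,\Vol(Z\cap K)\leq\Vol\big(Z\cap B(p,Ce^{s/2})\big)\leq Ce^{\frac{n-3}2s}.
\]
Letting $s\to\infty$, we find $\Vol(Z\cap K)=0$.

In particular, $U$ contains a compact set $K$ of positive volume. By Lemma \ref{cone}, $e^{-ns/2}\Vol(\psi_s(K))$ has a positive limit. As $\psi_s(K)\subset B(p,Ce^{s/2})$, the volume growth is Euclidean.
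\end{proof}

\section{The cone at infinity}

We now assume that $S\to0$ at infinity and prove Theorem \ref{C}. According to \cite{LW1}, compactly supported Lipschitz functions on $M$ satisfy
\begin{equation}
\Big(\int_M|u|^{\frac{2n}{n-2}}\Big)^{\frac{n-2}n}\leq C\int_M\big(|\nabla u|^2+Su^2\big), \label{sob}
\end{equation}
and there is $\kappa>0$ such that
\begin{equation}
\Vol(B(x,R))\geq\kappa R^n\quad\text{whenever }S\leq R^{-2}\text{ on }B(x,R). \label{kappa}
\end{equation}

\begin{lemma}\label{double}
There are constants $\Lambda\geq4$, $R_0$ and $r_1$ with the following property. If $f(y)\geq r_1$, then $B(y,R_0)$ contains a point with $\rho\geq2\Lambda$. If in addition $\rho(y)=\Lambda$, then some such point is joined to $y$ by a path of length less than $R_0$ in $\{\rho>1\}$.
\end{lemma}

\begin{proof}
For $y$ with $\rho(y)>1$, let $G$ be the component of $\{\rho>1\}$ containing $y$, and let $d_G$ be the distance from $y$ measured along paths in $G$. Set
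\[
v(R)=R^{-n}\,\Vol\{x\in G:\ d_G(x)<R,\ \rho(x)\geq2\}.
\]
Suppose $R\geq2$ and $S\leq R^{-2}$ on $B(y,R)$. The function
\[
u=\min\{\rho-1,1\}\cdot\min\{(2-2d_G/R)_+,1\}
\]
on $G$, extended by zero, is Lipschitz. Its gradient is at most $2/R$ almost everywhere on $\{\rho\geq2\}$, and at most $c$ on the rest of $B(y,R)$, which has volume at most $CR^{n-3}$ by Proposition \ref{vol}. Thus (\ref{sob}) implies
\begin{equation}
v(R/2)^{\frac{n-2}n}\leq C_1\Big(v(R)+\frac1R\Big), \label{rec}
\end{equation}
where $C_1$ is independent of $y$ and $R$.

We choose the constants in order. Decrease $\kappa$ so that $\kappa^{-2/n}\geq2C_1$. Take $\Lambda\geq4$ so large that $R_1=\Lambda/c_0\geq\max\{2,1/\kappa\}$. By Proposition \ref{vol}, there is a number $R_0$ of the form $2^jR_1$ such that
\begin{equation}
\Vol\big(\{\rho<2\Lambda\}\cap B(x,R_0)\big)<\kappa R_0^n\quad\text{for all }x\in M. \label{few}
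\end{equation}
Finally, take $r_1$ so that $S\leq R_0^{-2}$ on $B(y,R_0)$ whenever $f(y)\geq r_1$.

The first assertion follows from (\ref{kappa}) and (\ref{few}). If $\rho(y)=\Lambda$, then (\ref{rho}) and (\ref{kappa}) give $v(R_1)\geq\kappa$. For $2R_1\leq R\leq R_0$, inequality (\ref{rec}) shows that $v(R/2)\geq\kappa$ implies $v(R)\geq2\kappa-1/R\geq\kappa$. Hence $v(R_0)\geq\kappa$, and the second assertion follows from (\ref{few}).
\end{proof}

\begin{proposition}\label{dense}
There is $C_2$ such that, whenever $\Lambda\leq\lambda\leq d(p,x)/C_2$, the ball $B(x,C_2\lambda)$ contains a point with $\rho\geq\lambda$.
\end{proposition}

\begin{proof}
If $C_2$ is large, then $f(x)\geq r_1$. So there is $y_0\in B(x,R_0)$ with $\rho(y_0)\geq\Lambda$. Suppose $y_j$ has been chosen and $\Lambda\leq\rho(y_j)<\lambda$. Put $e^{s/2}=\rho(y_j)/\Lambda\geq1$ and $y=\psi_{-s}(y_j)$, so that $\rho(y)=\Lambda$.

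If $f(y)\geq r_1$, we take the path given by Lemma \ref{double} and map it by $\psi_s$. Both paths lie in $\{\rho>1\}$, where $g$ and $g_c$ are comparable, and $\psi_s$ multiplies $g_c$-lengths by $e^{s/2}$. We obtain a point $y_{j+1}$ with
\[
\rho(y_{j+1})\geq2\rho(y_j),\qquad d(y_j,y_{j+1})\leq cR_0\,\rho(y_j).
\]
Summing a geometric series, we see that all points so constructed lie in $B(x,C_3\lambda)$, where $C_3$ does not depend on $C_2$.

For $C_2$ large, Lemma \ref{cone} then gives $r(y_j)\geq C_2\lambda/2$. Hence
\[
2\sqrt{f(y)}\geq r(y)=\frac{\Lambda\,r(y_j)}{\rho(y_j)}\geq\frac{\Lambda C_2}2,
\]
so the condition $f(y)\geq r_1$ holds at every step. The construction therefore continues until $\rho(y_j)\geq\lambda$.
\end{proof}

Let $d_t$ be the distance of $g(t)$. Since $p$ is fixed by $\psi_s$, Lemma \ref{cone} shows that $d_t(p,\cdot)\to r$ uniformly on $U$.

\begin{lemma}\label{law}
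As $t\to1$, the distances $d_t$ converge locally uniformly on $U\times U$ to a distance $d_1$ of the form
\[
d_1(x,y)^2=r(x)^2+r(y)^2-2r(x)r(y)\cos\vartheta(x,y),
\]
where $\vartheta\in[0,\pi]$ depends only on the integral curves through $x$ and $y$.
\end{lemma}

\begin{proof}
Let $x,y$ lie in a compact set $K\subset U$, and let $\gamma:[0,\ell]\to M$ be a minimizing geodesic from $x$ to $y$ for $g(t)$, where $0\leq t<1$. Then $\ell\leq C$, and the curvature is bounded within a fixed distance $a$ of the endpoints. We use the second variation formula, as in \cite{H,P}, with the test functions $1$ and $\sqrt\xi$ cut off linearly on $[0,a]$ and $[\ell-a,\ell]$. It gives
\begin{equation}
\int_0^\ell\Ric(\gamma',\gamma')\,d\xi\leq C,\qquad\int_0^\ell\xi\,\Ric(\gamma',\gamma')\,d\xi\leq C. \label{second}
\end{equation}
These bounds are trivial if $\ell\leq2a$.

By the first bound, $d_t(x,y)+Ct$ is nondecreasing. It is also bounded and equicontinuous on $K\times K$, so $d_t$ converges locally uniformly. The limit $d_1$ agrees locally with the distance of $g_c$. It satisfies $d_1(\psi_sx,\psi_sy)=e^{s/2}d_1(x,y)$ and
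\[
|r(x)-r(y)|\leq d_1(x,y)\leq r(x)+r(y).
\]

By (\ref{F}) and the second bound in (\ref{second}),
\[
\ell\,\langle X,\gamma'(\ell)\rangle=F(y)-F(x)+\int_0^\ell\xi\,(F\circ\gamma)''\,d\xi\geq F(y)-F(x)+\frac{\ell^2}4-C(1-t).
\]
The left side is half the derivative of $d_t(x,\psi_sy)^2$ at $s=0$, whenever this derivative exists. Integrate along the curve $\psi_sy$ and let $t\to1$. We find that the Lipschitz function $P(s)=d_1(x,\psi_sy)^2$ satisfies
\[
P'\geq\frac12\big(P+r(\psi_sy)^2-r(x)^2\big)\quad\text{almost everywhere}.
\]
This says that the quotient
\[
\frac{d_1(x,y)^2-r(x)^2-r(y)^2}{r(x)\,r(y)}
\]
is nondecreasing as $y$ moves along the flow. By symmetry the same is true for $x$. But the quotient is unchanged when both points move for the same time. So it is constant in each variable separately, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Since $d_1$ is a distance, so is $\vartheta$ on $\Sigma$, see \cite[Proposition I.5.9]{BH}. The completion $\mathcal C$ of $(U,d_1)$ is the metric cone over the completion of $(\Sigma,\vartheta)$. The set $U$ is dense in $\mathcal C$, and it is open because its small closed balls are compact.

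Fix $A\geq1$ and $0<\eta<\frac14$, and let $R$ be large. Each point of $B(p,AR)$ is within distance $2\eta R$ of a point $x$ with $d(p,x)\geq\eta R$. By Proposition \ref{dense} with $\lambda=\eta R/C_2$, it is therefore within distance $3\eta R$ of a point where $\rho\geq\eta R/C_2$ and $r\leq(A+1)R$.

For $t=1-R^{-2}$, the map $\psi_{2\log R}$ is an isometry from $(M,g(t),p)$ to $(M,R^{-2}g,p)$. By (\ref{rhoscale}), for all $t$ near $1$ the $g(t)$-ball of radius $A$ about $p$ lies in the $3\eta$-neighborhood of
\[
K=\{x\in U:\ \rho(x)\geq\eta/C_2,\ r(x)\leq A+1\}.
\]
This is a compact subset of $U$ that does not depend on $t$. By Lemma \ref{law}, $d_t\to d_1$ uniformly on $K\times K$. Passing to the limit, we see that the ball of radius $A$ about the vertex of $\mathcal C$ also lies within distance $3\eta$ of $K$.

Since $A$ and $\eta$ are arbitrary, bounded subsets of $\mathcal C$ are totally bounded, so the link of $\mathcal C$ is compact. Moreover, $(M,R^{-2}g,p)$ converges to $\mathcal C$ in the pointed Gromov--Hausdorff sense. This completes the proof.
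\end{proof}

\end{document}
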